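\documentclass[12pt,twoside,a4paper]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amssymb,mathtools}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{conjecture}[thm]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dimH}{\dim_{\mathrm H}}
\newcommand{\dimL}{\dim_{\mathrm L}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\wid}{width}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\keywords{Projection theory, sums of Cantor sets, Kakeya problem}
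\subjclass[2020]{28A80 (primary), 42B25, 44A12 (secondary)}

\title[The Peres--Schlag problem for product sets]
{The sharp Peres--Schlag threshold for product sets\\
and fractal Kakeya-type sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the dimension threshold above which typical projections of a product
of regular Cantor sets have interior points. If $A_1,\dots,A_m\subset\RR$ are
Ahlfors regular of dimensions $s_i\in(0,1)$, then $t_1A_1+\dots+t_mA_m$
contains an interval for almost all coefficients when $\sum s_i>1+\min s_i$,
and this can fail whenever $\sum s_i<1+\min s_i$. For projections onto
$l$-planes and uniformly non-flat factors in $\RR^l$ with $\min s_i\le1$, the
threshold is $l+\min s_i$. The positive results follow from a criterion for
general compact sets, which asks for large sections over a Cantor set of
heights of arbitrarily small dimension. The main tool is an $L^p$-smoothing
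estimate, sharp up to $\eps$, for a fractal $k$-plane transform. The
counterexamples are built from cones.
\end{abstract}
\maketitle

\section{Introduction}

By the theorems of Marstrand and Mattila \cite{Mar,Mat75}, a Borel set
$E\subset\RR^n$ with $\dimH E>l$ projects onto a set of positive measure in
almost every $l$-plane. It is harder to decide when these projections contain
open sets. The basic result is due to Peres and Schlag
\cite[Corollary 6.2]{PS}.

\begin{thm}\label{thm:PS}
If $E\subset\RR^n$ is a Borel set with $\dimH E>2l$, then $\Pi_V(E)$ has
nonempty interior for almost every $V\in G(n,l)$.
\end{thm}

Hong, Liang and Shen \cite{HLS1} showed that the threshold over finite fields
is $l+1$, and that the Euclidean threshold is at least $l+1$. They
conjectured that equality holds. In \cite{HLS2} they deduced this conjecture
from the sharp Kakeya maximal estimate in $\RR^{l+1}$, which, as they explain,
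follows from a recent preprint of OpenAI on local smoothing. This leaves the
range
\[
    l<\dimH E\le l+1,
\]
in which typical projections have positive measure, but dimension alone does
not decide whether they have interior points.

Product sets are the classical examples in this range. Projections of
$A_1\times\dots\times A_m\subset\RR^m$ onto lines are the arithmetic sums
$t_1A_1+\dots+t_mA_m$. Whether such sums contain intervals is the subject of
Palis' conjecture, proved by Moreira and Yoccoz \cite{MY} for generic pairs
of dynamically defined Cantor sets with dimension sum greater than $1$.
Without dynamical structure there are sufficient conditions in terms of
thickness \cite{FW}. In terms of dimension, the best condition known to us is
$\sum\dimH A_i>2$, which comes from Theorem~\ref{thm:PS}.

In this paper we determine the threshold for products of Ahlfors regular
sets. It lies strictly between these two values and depends on the smallest
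factor. We also give a criterion for interior points that applies to sets
with no product structure and with dimension arbitrarily close to $l$. None
of our proofs uses the recent Kakeya theorems.

\subsection{Products of regular sets}

A compact set $A$ is \emph{Ahlfors $s$-regular} if it is the support of a
measure $\mu$ with $\mu(B(a,r))\simeq r^s$ for $a\in A$ and
$0<r\le\diam A$. The width of a bounded set $S\subset\RR^k$ is
$\wid S:=\inf_{|\theta|=1}\diam\{\theta\cdot u:u\in S\}$. The following
notion is the hyperplane diffuseness of \cite{BFKRW}.

\begin{defn}
A compact set $C\subset\RR^k$ with more than one point is \emph{diffuse} if
there is $\beta>0$ such that
\[
    \wid\big(C\cap B(a,r)\big)\ge\beta r
    \qquad\text{for all }a\in C\text{ and }0<r\le\diam C.
\]
\end{defn}

Diffuse sets can have arbitrarily small positive dimension. On the line they
are the uniformly perfect sets, and they include all Ahlfors regular sets of
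positive dimension. Our first main result is the following.

\begin{thm}\label{thm:main}
Let $m\ge2$, let $n_1,\dots,n_m\ge l\ge1$, and put $n=n_1+\dots+n_m$. Let
$0<s_i<n_i$, and suppose that $\min_i s_i\le1$.
\begin{enumerate}
\item[(a)] Suppose that
\[
    s_1+\dots+s_m>l+\min_i s_i .
\]
Then, for all diffuse Ahlfors $s_i$-regular sets $A_i\subset\RR^{n_i}$, the
projection $\Pi_V(A_1\times\dots\times A_m)$ has nonempty interior for almost
every $V\in G(n,l)$.
\item[(b)] Suppose that $s_1+\dots+s_m<l+\min_i s_i$. Then there are diffuse
Ahlfors $s_i$-regular sets $A_i\subset\RR^{n_i}$ for which this projection is
nowhere dense for almost every $V\in G(n,l)$.
\end{enumerate}
\end{thm}

The model case is $l=n_1=\dots=n_m=1$ with equal dimensions.

\begin{cor}\label{cor:sums}
Let $m\ge3$ and $0<s<1$. If $s>1/(m-1)$, then for all Ahlfors $s$-regular
sets $A_1,\dots,A_m\subset\RR$ the sum $t_1A_1+\dots+t_mA_m$ contains an
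interval for almost every $t\in\RR^m$. This is false for every $s<1/(m-1)$.
\end{cor}

For three summands, positive measure begins at $s=1/3$ and
Theorem~\ref{thm:PS} gives intervals above $s=2/3$. The true threshold for
intervals is $s=1/2$.

Part (b) of Theorem~\ref{thm:main} is a special case of the next proposition.

\begin{prop}\label{prop:cones}
Let $m\ge1$, $n=n_1+\dots+n_m>l$ and $0<s_i<n_i$. Suppose that
\[
    s_1+\dots+s_m<l+\min\{1,s_1,\dots,s_m\}.
\]
Then there are diffuse Ahlfors $s_i$-regular sets $A_i\subset\RR^{n_i}$ such
that $\Pi_V(A_1\times\dots\times A_m)$ is nowhere dense for almost every
$V\in G(n,l)$.
\end{prop}

The examples of Mattila \cite[Example 11.5]{Mat15} and of \cite{HLS1} lie in
an $(l+1)$-plane and are obtained by deleting translates of a Besicovitch
set. Ours come from a different obstruction: they resemble cones, with a
vertex that changes from one range of scales to the next. The case $m=1$
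shows that regularity and uniform non-flatness together do not lower the
threshold $l+1$. When $\min s_i>1$, the proposition gives the lower bound
$l+1$, which matches the upper bound in \cite{HLS2}.

\subsection{Sections and Kakeya-type sets}

For $E\subset\RR^d\times\RR^k$ and $u\in\RR^k$, write
$E_u:=\{y:(y,u)\in E\}$. Part (a) of Theorem~\ref{thm:main} follows from our
second main result.

\begin{thm}\label{thm:sections}
Let $k\ge l$, and let $E\subset\RR^d\times\RR^k$ be compact. Suppose that
there is a diffuse set $C\subset\RR^k$ such that
\[
    \dimH E_u>l\qquad\text{for every }u\in C.
\]
Then $\Pi_V(E)$ has nonempty interior for almost every $V\in G(d+k,l)$.
\end{thm}

The sections need not be regular, and they need not be related to one
another. Both $\dimH C$ and $\dimH E_u-l$ may be arbitrarily small. The bound
$l$ on the sections cannot be lowered, since a product of a set of box
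dimension less than $l$ with a sufficiently thin diffuse set has dimension
less than $l$.

The proof rests on an estimate for a $k$-plane transform in which Lebesgue
measure on each plane is replaced by a fractal measure. Given a probability
measure $\nu$ on $\RR^k$ and a function $g$ on $\RR^l\times\RR^k$, set
\[
    \cA g(x,T):=\int g(x-Tu,u)\,d\nu(u),
    \qquad x\in\RR^l,\quad T\in\RR^{l\times k}.
\]
Let $P_R$ be the Littlewood--Paley projection to frequencies $|\xi|\simeq R$
in the variable $x$.

\begin{thm}\label{thm:smoothing}
Every diffuse set $C\subset\RR^k$ carries a probability measure $\nu$ with
the following property. For each $\eps>0$ there is $p\in[2,\infty)$ such
that, for every $l\ge1$ and every ball $\cB\subset\RR^{l\times k}$,
\begin{equation}\label{eq:smoothing}
    \int_{\cB}\int_{\RR^l}|\cA P_Rg(x,T)|^p\,dx\,dT
    \lesssim R^{-k+\eps}\,\|P_Rg\|_{L^p(dx\,d\nu)}^p .
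\end{equation}
Here $g$ is any bounded Borel function with bounded support, and the implicit
constant is independent of $g$ and $R$.
\end{thm}

The exponent $k$ cannot be increased, even for Lebesgue measure on a ball:
take a bump function modulated by a frequency $\xi$ with $|\xi|\simeq R$, and
restrict to the matrices with $|T^{\mathsf T}\xi|\ll1$. Thus, for large $p$,
an arbitrarily thin diffuse set smooths almost as well as a full $k$-plane.
One consequence is a fractal version of Falconer's theorem \cite{Fal} that
$(n,k)$-Besicovitch sets do not exist for $k>n/2$.

\begin{cor}\label{cor:kakeya}
Let $k>l$, let $C\subset\RR^k$ be diffuse, and let $K\subset\RR^l\times\RR^k$
be a Borel set. Suppose that for each $T$ in a subset of $\RR^{l\times k}$ of
positive measure there is $x_T\in\RR^l$ with
$\{(x_T-Tu,u):u\in C\}\subset K$. Then $K_u$ has positive Lebesgue measure
for some $u\in C$.
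\end{cor}

The only property of $\nu$ that we need is that its high convolution powers
have Frostman exponent close to $k$. Such flattening results are due to Rossi
and Shmerkin \cite{RS} on the line and to Khalil \cite{Kha} in higher
dimensions; we include a short proof of the version used here. We convert
flattening into a decoupling inequality and iterate it. The passage from
decoupling to $L^p$-smoothing is familiar from Pramanik and Seeger
\cite{PrS}, and our pairing of complementary scales resembles that of Dyatlov
and Jin \cite{DJ}. To deduce Theorem~\ref{thm:sections} we truncate a
projected density, an idea that we take from \cite{HLS2}. In related work,
Orponen and Shmerkin \cite{OS} prove dimension estimates for projections when
the measure on the \emph{directions} is uniformly perfect, and {\L}aba and
Pramanik \cite{LP} bound maximal averages over certain random Cantor sets.

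\subsection{Products of arbitrary sets}

Theorem~\ref{thm:main} does not cover irregular factors, nor subsets of the
line when $l\ge2$. In these cases we do not obtain the exact threshold. We do
determine its excess over $l$ up to a logarithm when the factors have equal
dimension.

\begin{thm}\label{thm:arbitrary}
Let $E\subset\RR^d$ and $A_1,\dots,A_k\subset\RR$ be Borel sets of positive
Hausdorff dimension. Suppose that one of the following holds:
\begin{enumerate}
\item[(i)] $2^k>l$ and $\dimH E>l(1+2^{-k})$;
\item[(ii)] $2^{k-1}\ge l$, $\dimH E>l$, and $A_1$ is diffuse.
\end{enumerate}
Then $\Pi_V(E\times A_1\times\dots\times A_k)$ has nonempty interior for
almost every $V\in G(d+k,l)$.
\end{thm}

For example, consider a product of $n$ Borel subsets of $\RR$ of dimension
$s$, with $n$ large. Taking $k=\lceil\log_2n\rceil$ in (i) gives interior
points when
\[
    s>\frac{l}{n-1-\lceil\log_2 n\rceil}.
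\]
For Ahlfors regular factors, (ii) replaces $\log_2n$ by $\log_2l$.
Proposition~\ref{prop:cones} gives counterexamples when $s<l/(n-1)$. We
expect the last bound to be the truth for regular factors, as would follow
from the next statement.

\begin{conjecture}
Theorem~\ref{thm:sections} holds for all $k,l\ge1$.
\end{conjecture}

A proof along our lines would require a Kakeya theorem in $\RR^{l+1}$ in
which every segment is replaced by a thin Cantor subset. We have not proved
this for $l\ge2$. The case of equality in Theorem~\ref{thm:main} is also left
open.

\subsection*{Notation}

We write $\gamma_{n,l}$ for the invariant probability measure on $G(n,l)$ and
$\Pi_V$ for the orthogonal projection onto $V$. Balls are closed. Matrices
carry the Hilbert--Schmidt inner product, so that
$\xi\cdot Tu=\langle T,\xi\otimes u\rangle$ and $|\xi\otimes u|=|\xi||u|$.
The notation $X\lesssim Y$ means that $X\le CY$ for a constant $C$ depending
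only on the fixed data, and $X\simeq Y$ means $X\lesssim Y\lesssim X$. The
letter $R$ ranges over $2,4,8,\dots$. We use a smooth decomposition
$\mathrm{Id}=P_{\le1}+\sum_RP_R$ on $\RR^l$, with the multiplier of $P_R$
supported in $R/2\le|\xi|\le2R$. The $s$-energy of a measure is $I_s(\mu)$.
The \emph{lower dimension} $\dimL A$ is the supremum of those $s$ for which
covering $A\cap B(a,r)$ by balls of radius $r'$ requires $\gtrsim(r/r')^s$
balls, for all $a\in A$ and $0<r'<r\le\diam A$.

\subsection*{Organization}

Section~\ref{sec:smoothing} contains the proofs of
Theorem~\ref{thm:smoothing} and Corollary~\ref{cor:kakeya}. In
Section~\ref{sec:sections} we deduce Theorem~\ref{thm:sections} and
Theorem~\ref{thm:main}(a). Theorem~\ref{thm:arbitrary} is proved in
Section~\ref{sec:arbitrary}, and Proposition~\ref{prop:cones} in
Section~\ref{sec:cones}.

\section{Fractal $k$-plane Kakeya sets}\label{sec:smoothing}

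In this section we prove Theorem~\ref{thm:smoothing}. We construct the
measure $\nu$, show that sums of many independent samples from it do not
concentrate, and use this to count the terms that survive when an even power
of $\cA P_Rg$ is expanded.

The construction of $\nu$ is a standard tree argument. Its last assertion
will be needed only in Section~\ref{sec:cones}. If $\nu(I)>0$, we write
$\nu_I$ for the normalized restriction of $\nu$ to $I$, and $u_I$ for the
barycenter of $\nu_I$.

\begin{lem}\label{lem:tree}
Let $C\subset\RR^k$ be diffuse, with $\diam C=1$. There are $b,c\in(0,1/2)$,
a probability measure $\nu$ on $C$, and nested finite partitions $\cD_j$ of
$\spt\nu$ into compact sets of positive measure, with
$\cD_0=\{\spt\nu\}$, such that
\begin{equation}\label{eq:tree}
    \diam I\le b^j
    \quad\text{and}\quad
    \Var_{\nu_I}(\theta\cdot u)\ge c\,b^{2j}
    \qquad(I\in\cD_j,\ |\theta|=1).
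\end{equation}
If $0<s<\dimL C$, one can also arrange that $\spt\nu$ is diffuse and Ahlfors
$s$-regular.
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:tree}]
Let $\beta\le1$ be a diffuseness constant for $C$, and let $b\le\beta/32$. We
build a tree of balls centered on $C$, those of generation $j$ having radius
$b^j/2$. The root is any such ball of radius $1/2$.

Given a ball $B(a,r)$ of the tree, let $S$ be a maximal
$(\beta r/8)$-separated subset of $C\cap B(a,r/2)$. Then $\#S\le N$ for some
$N=N(k,\beta)$, the set $S$ is $4br$-separated, and
\[
    \wid S\ge\beta r/2-2\cdot\beta r/8=\beta r/4.
\]
The children of $B(a,r)$ are the balls $B(a',br)$ with $a'\in S$. They lie in
$B(a,r)$ and are at distance at least $2br$ from one another. Let $\nu$ divide
the mass of each ball equally among its children, and let $\cD_j$ consist of
the intersections of $\spt\nu$ with the balls of generation $j$.

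For each unit vector $\theta$, two of the children have images under
$u\mapsto\theta\cdot u$ at distance at least $\beta r/4-2br\ge\beta r/8$.
Each has relative mass at least $1/N$. The variance on $B(a,r)$ is therefore
at least $N^{-2}(\beta r/8)^2$, which gives \eqref{eq:tree}. The same
observation shows that $\spt\nu$ is diffuse.

Now let $s<s'<\dimL C$. A maximal $4br$-separated subset of $C\cap B(a,r/2)$
containing $S$ has $\gtrsim b^{-s'}$ points. Hence, if $b$ is small and
$b^{-s}$ is an integer, we can enlarge $S$ at every step to a $4br$-separated
set of exactly $N=b^{-s}$ points. The preceding arguments still apply. Each
cell of $\cD_j$ now has mass $b^{sj}$ and diameter at most $b^j$, and lies at
distance at least $b^j$ from the other cells. Thus $\spt\nu$ is Ahlfors
$s$-regular.
\end{proof}

For the rest of this section, $\nu$ is the measure from
Lemma~\ref{lem:tree}. The next lemma is the flattening statement; compare
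\cite{Kha,RS}.

\begin{lem}\label{lem:flat}
For every $\eps\in(0,1)$ there are $N_0$ and $C_\eps$ with the following
property. Let $I\in\cD_j$, let $N\ge N_0$, and let $U_1,\dots,U_N$ be
independent with law $\nu_I$. Then, for all signs $\sigma_i\in\{\pm1\}$, all
$z\in\RR^k$ and all $r>0$,
\[
    \PP\Big(\Big|\sum_{i=1}^N\sigma_iU_i-z\Big|\le rb^j\Big)
    \le C_\eps r^{k-\eps}.
\]
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:flat}]
After dilation by $b^{-j}$, the measure $\nu_I$ satisfies \eqref{eq:tree} with
the same constants. We may therefore take $j=0$. By conditioning on the
surplus variables, it suffices to treat one value of $N$. Let $\rho=b^M$,
where the large integer $M$ will be chosen below, and let
$N=\lceil\rho^{-2}\rceil$.

Let $\mathcal F_h$ be generated by the cells of $\cD_{hM}$ containing
$U_1,\dots,U_N$, and put
\[
    S=\sum_i\sigma_iU_i,\qquad
    S_h=\EE[S\mid\mathcal F_h],\qquad
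    Y_h=\rho^{1-h}(S_h-z).
\]
Then $Y_{h+1}=\rho^{-1}Y_h+Z$, where $Z=\rho^{-h}(S_{h+1}-S_h)$.

Condition on $\mathcal F_h$. The vector $Z$ is a sum of $N$ independent
centered vectors $X_i$ with $|X_i|\le1$. By \eqref{eq:tree} and the law of
total variance, $\Var(\theta\cdot X_i)\ge c-\rho^2\ge c/2$ for all unit
vectors $\theta$, once $M$ is large. Let $X_i'$ be an independent copy of
$X_i$. Since $\cos x\le1-x^2/4$ for $|x|\le2$, we have
\[
    |\EE e^{\mathrm it\cdot X_i}|^2=\EE\cos\big(t\cdot(X_i-X_i')\big)
    \le e^{-c|t|^2/4}\qquad(|t|\le1).
\]
Esseen's concentration inequality \cite{Ess} gives
\[
    \sup_y\PP(|Z-y|\le1)
    \lesssim\int_{|t|\le1}|\EE e^{\mathrm it\cdot Z}|\,dt
    \lesssim N^{-k/2}\le\rho^k .
\]
Summing over a covering of $\RR^k$ by unit balls, we obtain
\begin{equation}\label{eq:esseen}
    \EE\big[e^{-|Y_{h+1}|/2}\bigm|\mathcal F_h\big]\lesssim\rho^k.
\end{equation}
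Let $\alpha=\eps/(2k)$. Since $N\rho^2\le2$, Hoeffding's lemma applied to each
coordinate of $Z$ gives
\begin{equation}\label{eq:hoeffding}
    \EE\big[e^{\rho|Z|/\alpha}\bigm|\mathcal F_h\big]
    \le2k\exp\big(kN\rho^2/(2\alpha^2)\big)\le 2ke^{k/\alpha^2}.
\end{equation}

We have $|Y_h|\le\frac12|Y_{h+1}|+\rho|Z|$, and hence
\[
    e^{-|Y_{h+1}|}\le e^{-|Y_h|}\,e^{-|Y_{h+1}|/2}\,e^{\rho|Z|}.
\]
H\"older's inequality with exponents $1/(1-\alpha)$ and $1/\alpha$, together
with \eqref{eq:esseen} and \eqref{eq:hoeffding}, yields
\[
    \EE\big[e^{-|Y_{h+1}|}\bigm|\mathcal F_h\big]
    \le C_1\rho^{k-\eps/2}e^{-|Y_h|},
\]
where $C_1$ depends only on $k,c,\eps$. Fix $M$ so large that
$C_1\rho^{\eps/2}\le1$. By induction, $\EE e^{-|Y_h|}\le\rho^{h(k-\eps)}$ for
all $h\ge0$.

Finally, $|S-S_h|\le N\rho^h$. Thus $|S-z|\le\rho^h$ implies $|Y_h|\le N+1$,
and so
\[
    \PP(|S-z|\le\rho^h)\le e^{N+1}\rho^{h(k-\eps)}.
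\]
For $r\le1$ the lemma follows by choosing $h$ with $\rho^{h+1}<r\le\rho^h$.
For $r>1$ it is trivial.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:smoothing}]
By a dilation we may assume that $\diam C=1$. Let $\nu$ be given by
Lemma~\ref{lem:tree}. We prove \eqref{eq:smoothing} with $2\eps$ in place of
$\eps$, where $0<\eps<1/2$. Fix an even integer $p$ with $p-1\ge N_0$, where
$N_0$ comes from Lemma~\ref{lem:flat}. Let $\rho=b^M$, where $M$ is a new
large integer, to be chosen independently of $R$.

A smooth partition of unity in frequency splits $P_Rg$ into $O_\rho(1)$
pieces $f$ with $\|f\|_p\lesssim_\rho\|P_Rg\|_p$, such that for each piece
\[
    \spt\widehat f(\cdot,u)\subset B(\xi_0,\rho R)
    \quad\text{for all }u,
    \qquad\text{where } R/2\le|\xi_0|\le2R.
\]
It suffices to treat one such piece. Choose a Schwartz function $\chi$ on
$\RR^{l\times k}$ with $|\chi|\ge1$ on $\cB$ and with $\widehat\chi$ supported
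in the unit ball. For each cell $I$, define
\[
    F_I(x,T):=\chi(T)\int f(x-Tu,u)\,d\nu_I(u).
\]
We claim that if $I\in\cD_{hM}$ and $R\rho^{h+1}\ge1$, then
\begin{equation}\label{eq:step}
    \|F_I\|_p^p\le C_2\,\rho^{k-\eps}
    \sum_{J\in\cD_{(h+1)M},\ J\subset I}\nu_I(J)\,\|F_J\|_p^p .
\end{equation}
The norms are taken over all $(x,T)$, and $C_2$ does not depend on $\rho$,
$R$, $I$ or $f$.

To prove the claim, put $G_J(x,T):=F_J(x+Tu_I,T)$ and $w_J:=\nu_I(J)$. This
change of variables preserves measure, so $\|G_J\|_p=\|F_J\|_p$ and
$\|F_I\|_p=\|\sum_Jw_JG_J\|_p$. By Fourier inversion,
\[
    G_J(x,T)=\chi(T)\iint\widehat f(\xi,u)\,e^{2\pi\mathrm i\xi\cdot x}\,
    e^{-2\pi\mathrm i\langle T,\,\xi\otimes(u-u_I)\rangle}\,d\xi\,d\nu_J(u).
\]
For $\xi\in B(\xi_0,\rho R)$ and $u\in J$ we have
\[
    |\xi\otimes(u-u_I)-\xi_0\otimes(u_J-u_I)|
    \le|\xi-\xi_0||u-u_I|+|\xi_0||u-u_J|\le3R\rho^{h+1}.
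\]
Hence, for fixed $x$, the Fourier transform of $G_J(x,\cdot)$ is supported
within distance $4R\rho^{h+1}$ of $-\xi_0\otimes(u_J-u_I)$.

Now expand
\begin{equation}\label{eq:expand}
    \|F_I\|_p^p=\sum_{J_1,\dots,J_p}w_{J_1}\cdots w_{J_p}
    \iint G_{J_1}\overline{G_{J_2}}\cdots
    G_{J_{p-1}}\overline{G_{J_p}}\,dT\,dx .
\end{equation}
The terms involving $u_I$ cancel in the alternating sum of the frequencies.
The integral in $T$ therefore vanishes unless
$|\xi_0\otimes\sum_i(-1)^iu_{J_i}|\le4pR\rho^{h+1}$, and this forces
\begin{equation}\label{eq:resonance}
    \Big|\sum_{i=1}^p(-1)^iu_{J_i}\Big|\le8p\rho^{h+1}.
\end{equation}
For each tuple satisfying \eqref{eq:resonance}, we bound the integral in
\eqref{eq:expand} by $\frac1p\sum_i\|G_{J_i}\|_p^p$, using the
arithmetic--geometric mean inequality.

Fix an index $i$ and the cell $J_i$. If \eqref{eq:resonance} holds and
$U_{i'}\in J_{i'}$ for all $i'\ne i$, then $\sum_{i'\ne i}(-1)^{i'}U_{i'}$
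lies in a ball of radius $9p\rho\cdot\rho^h$ determined by $J_i$. By
Lemma~\ref{lem:flat}, the sum of $\prod_{i'\ne i}w_{J_{i'}}$ over these tuples
is at most $C_\eps(9p\rho)^{k-\eps}$. This proves \eqref{eq:step} with
$C_2=C_\eps(9p)^k$.

Choose $M$ so that $C_2\le\rho^{-\eps}$, and let $H$ be the largest integer
with $R\rho^H\ge1$. Applying \eqref{eq:step} for $h=0,\dots,H-1$, and then
Jensen's inequality, we get
\[
    \|\chi\,\cA f\|_p^p
    \le\rho^{H(k-2\eps)}\sum_{J\in\cD_{HM}}\nu(J)\|F_J\|_p^p
    \le\rho^{H(k-2\eps)}\,\|\chi\|_p^p\,\|f\|_{L^p(dx\,d\nu)}^p .
\]
Since $\rho^H<(\rho R)^{-1}$, the theorem follows.
\end{proof}

The operator $\cA$ commutes with $P_R$. Bernstein's inequality in $x$
therefore turns \eqref{eq:smoothing} into the maximal estimate
\begin{equation}\label{eq:maximal}
    \int_{\cB}\sup_x|\cA P_Rg(x,T)|^p\,dT
    \lesssim R^{\,l-k+\eps}\,\|P_Rg\|_{L^p(dx\,d\nu)}^p .
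\end{equation}

\begin{proof}[Proof of Corollary~\ref{cor:kakeya}]
Take $\eps=1/2$. Since $k>l$, we can sum \eqref{eq:maximal} over $R$. The term
$P_{\le1}g$ is handled by H\"older's inequality. For continuous compactly
supported $g$, the Littlewood--Paley expansion converges uniformly, and we
obtain
\[
    \int_{\cB}\sup_x|\cA g(x,T)|^p\,dT\lesssim\|g\|_{L^p(dx\,d\nu)}^p .
\]
By monotone convergence, this also holds when $g$ is the indicator of an open
set $O\supset K$. For a large ball $\cB$, the left side is then bounded below
by a positive constant independent of $O$. By outer regularity, $K$ has
positive $dx\,d\nu$ measure, and Fubini's theorem completes the proof.
\end{proof}

\section{A sharp projection theorem for sections and products}
\label{sec:sections}

In this section we prove Theorem~\ref{thm:sections}. We first project each
section and replace the resulting density by a bounded function with a little
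smoothness. The estimate \eqref{eq:maximal} then shows that averaging over the
heights produces a continuous function.

It is convenient to work with linear maps $L\in\RR^{l\times n}$. If $L$ is a
standard Gaussian matrix, then $V=(\ker L)^\perp$ has law $\gamma_{n,l}$, and
$L(E)$ is the image of $\Pi_V(E)$ under an isomorphism $V\to\RR^l$. So it is
enough to show that $L(E)$ has nonempty interior for almost every $L$.

For compact $E$, the maps $L$ with this property form a Borel set, because the
condition that $L(E)$ contains a given ball is closed. By Fubini's theorem, we
may therefore choose the columns of $L$ one block at a time.

\begin{lem}\label{lem:truncate}
Let $E\subset\RR^d\times\RR^k$ be compact, let $\nu$ be a probability measure
on $\RR^k$, and let $l<s<l+1$. Suppose that the set $\{u:\dimH E_u>s\}$ is not
$\nu$-null. Then, for almost every $S\in\RR^{l\times d}$, there is a Borel
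function $g:\RR^l\times\RR^k\to[0,1]$ that vanishes outside
$\{(Sy,u):(y,u)\in E\}$, has $\iint g\,dx\,d\nu>0$, and satisfies
\begin{equation}\label{eq:decay}
    \|P_Rg\|_{L^p(dx\,d\nu)}^p\lesssim_p R^{\,l-s}
    \qquad(2\le p<\infty).
\end{equation}
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:truncate}]
For $M\in\mathbb N$, consider the pairs $(u,\mu)$ in which $\mu$ is a
probability measure on $E_u$ with $I_s(\mu)\le M$. They form a compact set in
the weak topology, since $E$ is compact and the energy is lower
semicontinuous. By Frostman's lemma, for some $M$ the projection $C'$ of this
set to the variable $u$ has $\nu(C')>0$. A Borel selection
\cite[Theorem 18.18]{Kec} gives such measures $\mu_u$, $u\in C'$, depending
measurably on $u$.

For a standard Gaussian matrix $S$,
\[
    \EE\,|\widehat{S_\#\mu_u}(\xi)|^2
    =\iint e^{-2\pi^2|\xi|^2|y-y'|^2}\,d\mu_u(y)\,d\mu_u(y').
\]
Integrating against $|\xi|^{s-l}d\xi$ over $\RR^l$ gives a constant multiple
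of $I_s(\mu_u)$. Hence, for almost every $S$,
\begin{equation}\label{eq:sobolev}
    \int_{C'}\int_{\RR^l}|\xi|^{s-l}\,|\widehat{S_\#\mu_u}(\xi)|^2
    \,d\xi\,d\nu(u)<\infty .
\end{equation}
Fix such an $S$. The measure $\int_{C'}(S_\#\mu_u)\times\delta_u\,d\nu(u)$
then has a Borel density $f\ge0$ in $L^2(dx\,d\nu)$. We may take $f$ to vanish
outside the compact set $\{(Sy,u):(y,u)\in E\}$. Following \cite{HLS2}, put
$g:=\min\{f,1\}$.

Let $\tau_z$ denote translation by $z$ in the variable $x$. By Plancherel's
theorem and \eqref{eq:sobolev},
\[
    \|\tau_zg-g\|_2^2\le\|\tau_zf-f\|_2^2\lesssim|z|^{s-l}.
\]
The kernel of $P_R$ has the form $R^l\psi(R\,\cdot)$, where $\psi$ is a
Schwartz function with integral zero. Therefore
\[
    \|P_Rg\|_2\le\int R^l|\psi(Rz)|\,\|\tau_zg-g\|_2\,dz
    \lesssim R^{-(s-l)/2}.
\]
Since $\|P_Rg\|_\infty\lesssim1$, we obtain \eqref{eq:decay}.
\end{proof}

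The exponent in \eqref{eq:decay} does not depend on $p$. This allows us to use
the very large values of $p$ required by Theorem~\ref{thm:smoothing}.

\begin{proof}[Proof of Theorem~\ref{thm:sections}]
Let $\nu$ be the measure on $C$ from Theorem~\ref{thm:smoothing}. The
hypothesis of Lemma~\ref{lem:truncate} holds for some rational
$s\in(l,l+1)$. Fix $S$ and $g$ as in that lemma. Apply \eqref{eq:maximal} with
$\eps=(s-l)/2$. Since $k\ge l$, we obtain
\[
    \int_{\cB}\sup_x|\cA P_Rg(x,T)|^p\,dT
    \lesssim R^{\,l-k+\eps}R^{\,l-s}\le R^{-\eps}
\]
for every ball $\cB$. Put $G_T:=\cA g(\cdot,T)$. Taking $p$-th roots and
summing over $R$, we find that
\[
    \sum_R\|P_RG_T\|_\infty<\infty\qquad\text{for almost every }T.
\]
For these $T$, the function $G_T$ agrees almost everywhere with a continuous
function. Its integral is $\iint g\,dx\,d\nu>0$, and it vanishes outside the
compact set $\{Sy+Tu:(y,u)\in E\}$. That set therefore contains a ball. Thus
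$L(E)$ has nonempty interior for almost every $L=(S\ T)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Order the factors so that $s_m$ is smallest. Under the hypothesis of (a),
\[
    \dimH(A_1\times\dots\times A_{m-1})\ge s_1+\dots+s_{m-1}>l.
\]
Apply Theorem~\ref{thm:sections} with $C=A_m$ and $k=n_m$. Part (b) is
contained in Proposition~\ref{prop:cones}, which is proved in
Section~\ref{sec:cones}.
\end{proof}

\section{A projection theorem for products of arbitrary sets}
\label{sec:arbitrary}

In this section we prove Theorem~\ref{thm:arbitrary}. Each additional factor
doubles the codimension of the set on which the density oscillates. The same
two-point mechanism underlies Bourgain's condition $2^{k-1}+k\ge n$ for
$(n,k)$-Besicovitch sets \cite{Bou}.

For a bounded Borel function $g$ on $\RR^l$ with bounded support, define
\[
    \omega(g):=\sup\big\{\kappa\ge0:\ \|P_Rg\|_p^p\lesssim R^{-\kappa}
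    \text{ for some }p\in[2,\infty)\big\}.
\]
If $\omega(g)>l$, Bernstein's inequality shows that $g$ agrees almost
everywhere with a continuous function.

\begin{lem}\label{lem:double}
Let $\nu$ be a compactly supported probability measure on $\RR$ with
$\nu(B(u,r))\lesssim r^\alpha$ for some $\alpha>0$. For $v\in\RR^l$, put
$g_v(x):=\int g(x-uv)\,d\nu(u)$. Then $\omega(g_v)\ge2\omega(g)$ for almost
every $v$.
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:double}]
Suppose that $\|P_Rg\|_p^p\lesssim R^{-\kappa}$, and let $\eps>0$. Put
$\phi=|P_Rg|$ and $r=R^{-\eps/l}$, and define
\begin{align*}
    F(x,v)&:=\int\phi(x-uv)\,d\nu(u),\\
    \Theta(x,v)&:=\iint_{|u-u'|\ge r}
    \phi(x-uv)\phi(x-u'v)\,d\nu(u)\,d\nu(u').
\end{align*}
Then $|P_Rg_v|\le F\lesssim1$, $\int F\,dx\lesssim1$ and
$F^2\le\Theta+O(r^\alpha)$. The map $(x,v)\mapsto(x-uv,x-u'v)$ has Jacobian
$|u-u'|^l$. Hence Jensen's inequality gives
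\[
    \iint\Theta^p\,dx\,dv\le r^{-l}\|\phi\|_p^{2p}\lesssim R^{-2\kappa+\eps}.
\]
At each point, either $F^2\le2\Theta$ or $F^2\lesssim r^\alpha$. For
$p'\ge2p$ we therefore have
\[
    F^{p'}\lesssim\Theta^p+r^{\alpha(p'-1)/2}F.
\]
If $p'$ is large enough, it follows that
$\int_{\cB}\|P_Rg_v\|_{p'}^{p'}\,dv\lesssim R^{-2\kappa+\eps}$ for every ball
$\cB\subset\RR^l$. Consequently
$\sum_RR^{2\kappa-2\eps}\|P_Rg_v\|_{p'}^{p'}$ is finite for almost every $v$.
Now let $\kappa\to\omega(g)$ and $\eps\to0$ along sequences.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:arbitrary}]
Passing to subsets, we may assume that all the sets are compact. Choose
$s<\min\{\dimH E,l+1\}$, with $s>l(1+2^{-k})$ in case (i) and $s>l$ in case
(ii). Apply Lemma~\ref{lem:truncate} to $E\times\{0\}$ and a point mass. For
almost every $S$, this gives a bounded function $g\ge0$ with positive
integral, vanishing outside $S(E)$, such that
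$\|P_Rg\|_p^p\lesssim R^{l-s}$ for all $p\ge2$.

In case (i), apply Lemma~\ref{lem:double} successively with Frostman measures
on $A_1,\dots,A_k$. For almost every choice of $v_1$, then of $v_2$, and so
on, we obtain a function $G$ with positive integral that vanishes outside
\[
    S(E)+A_1v_1+\dots+A_kv_k
\]
and satisfies $\omega(G)\ge2^k(s-l)>l$. This compact set therefore contains a
ball.

In case (ii), use Theorem~\ref{thm:smoothing} for the first step, with
$C=A_1$ and $\eps=(s-l)/2$. It gives
\[
    \int_{\cB}\|P_Rg_{v_1}\|_p^p\,dv_1\lesssim R^{-1-\eps},
\]
so that $\omega(g_{v_1})>1$ for almost every $v_1$. The remaining $k-1$ steps
use Lemma~\ref{lem:double} and yield $\omega(G)>2^{k-1}\ge l$. We conclude as
before.
\end{proof}

\section{A conical threshold example}\label{sec:cones}

In this section we prove Proposition~\ref{prop:cones}. If the directions from
a point $q$ to a set $F$ form a set of dimension less than $l$, then
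$\Pi_V(q)\notin\Pi_V(F)$ for almost every $V$. We arrange this kind of
invisibility for countably many points $q$, one at a time. At each stage the
factors are made to resemble geometric progressions with a common ratio, so
that their product has few directions. As in Mattila's example, a countable
dense family of holes then destroys all interior points.

\begin{proof}[Proof of Proposition~\ref{prop:cones}]
\emph{Step 1: digits.}
Choose $0<\sigma<\min\{1,s_1,\dots,s_m\}$ and $t_i\in(s_i,n_i)$ such that
\[
    2\eta:=l+\sigma-\sum_it_i>0.
\]
Since $\sigma<t_i<n_i$, we can write $t_i=\sum_{a=1}^{n_i}\alpha_{i,a}$ with
all $\alpha_{i,a}\in(0,1)$ and $\alpha_{i,1}\ge\sigma$. For a large integer
$Q$, put
\[
    N_{i,a}:=\lceil Q^{\alpha_{i,a}}\rceil\in[2,Q/2],\qquad
    D_i:=\prod_{a=1}^{n_i}\{0,1,\dots,N_{i,a}-1\}.
\]
Call a tuple in $D_1\times\dots\times D_m$ \emph{reduced} if at least one of
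its $m$ entries has first coordinate zero. We fix $Q$ so large that the number
of reduced tuples is at most
\begin{equation}\label{eq:reduced}
    m2^nQ^{\sum t_i-\sigma}\le Q^{\,l-\eta}.
\end{equation}

\emph{Step 2: logarithmic coordinates.}
Let $w\in\RR^d$, where $d\le n$ and $|w|_\infty\ge3$. If
$|w^1|=|w|_\infty$, define
\[
    \Psi_w(z):=w-w^1e^{z^1}(1,z^2,\dots,z^d).
\]
Otherwise, permute the coordinates of the target so that the largest
coordinate of $w$ plays the role of $w^1$. The map $\Psi_w$ is injective, and
$\Psi_w([-2,2]^d)$ contains the unit ball. There is $\lambda=\lambda(n)\ge1$
such that
\begin{equation}\label{eq:bilip}
    \lambda^{-1}|z-z'|\le\frac{|\Psi_w(z)-\Psi_w(z')|}{|w|_\infty}
    \le\lambda|z-z'|\qquad(z,z'\in[-3,3]^d).
\end{equation}
Moreover, translation in the first coordinate corresponds to dilation about
$w$:
\begin{equation}\label{eq:dilate}
    \Psi_w(z+\tau e_1)-w=e^\tau\big(\Psi_w(z)-w\big).
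\end{equation}

\emph{Step 3: the construction.}
Let $\mathcal Q$ be the set of $q=(q_1,\dots,q_m)\in\prod_i\mathbb Q^{n_i}$
with $|q_i|_\infty\ge3$ for every $i$. Assign a point of $\mathcal Q$ to each
stage $h=0,1,2,\dots$, using every point infinitely often. Put
$c_0=(2\lambda\sqrt n)^{-1}$ and $c_1=c_0/(4\lambda Q)$. We construct radii
$r_h$ and finite $4r_h$-separated sets $X_i(h)\subset\RR^{n_i}$, starting from
$r_0=1$ and $X_i(0)=\{0\}$.

Let $q$ be the point assigned to stage $h$, and let $j_i$ be the integer with
\[
    c_0r_h/Q<|q_i|_\infty Q^{-j_i}\le c_0r_h.
\]
For $M\ge0$, define
\begin{equation}\label{eq:generation}
    X_i(h,M):=\Big\{\Psi_{q_i}\Big(\Psi_{q_i}^{-1}(x)
    +\sum_{j=j_i+1}^{j_i+M}Q^{-j}d_{i,j}\Big):
    \ x\in X_i(h),\ d_{i,j}\in D_i\Big\}.
\end{equation}
By \eqref{eq:bilip}, each of these points is within $r_h/4$ of the point $x$
from which it comes, and distinct choices of $x$ and of the digits give points
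at least $4c_1r_hQ^{-M}$ apart. For a large integer $M_h$, to be chosen in
Step 5, set
\[
    X_i(h+1):=X_i(h,M_h),\qquad r_{h+1}:=c_1r_hQ^{-M_h}.
\]
All the points stay in the unit ball, so the construction can be continued.
The sets $X_i(h)$ increase with $h$, since $0\in D_i$. Let $F_i$ be the
closure of $\bigcup_hX_i(h)$, and let $F:=F_1\times\dots\times F_m$.

\emph{Step 4: the sets $F_i$ are diffuse and large.}
Regard the sets $X_i(h,M)$ with $0\le M<M_h$ as the successive generations of
a tree, and give $X_i(h,M)$ the scale $\rho=r_hQ^{-M}$. The ratio of
consecutive scales is $1/Q$, except at the end of a stage, where it is
$c_1/Q$. A generation of scale $\rho$ is $4c_1\rho$-separated. Each of its
points has $\#D_i\ge Q^{t_i}$ children, and all its descendants lie within
distance $\rho$ of it.

The children of $x=\Psi_{q_i}(z)$ include $x$ and the points
$\Psi_{q_i}(z+\tau e_a)$, $1\le a\le n_i$, where $\tau=Q^{-j_i-M-1}$. Up to
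the permutation in Step 2, their differences from $x$ are $-q_i^1e^{z^1}$
times the vectors
\[
    (e^\tau-1)(1,z^2,\dots,z^{n_i}),\quad\tau e_2,\quad\dots,\quad\tau e_{n_i}.
\]
These vectors form a triangular system, $|z|_\infty\le3$, and
$|q_i|_\infty\tau\simeq\rho$. Hence the set of children has width
$\gtrsim\rho$, with a constant depending only on $n$ and $Q$. Every ball of
radius $r\le1$ centered on $F_i$ contains all the descendants of some point of
a generation of scale $\rho\simeq r$. It follows that $F_i$ is diffuse.

Suppose that $M_h\ge M_*$ for all $h$. After $N$ further generations, such a
point has at least $Q^{t_iN}$ descendants, and their mutual distances are
$\gtrsim r\,Q^{-N}c_1^{N/M_*}$. Therefore
\[
    \dimL F_i\ge\frac{t_i\log Q}{\log Q+M_*^{-1}\log(1/c_1)}>s_i,
\]
provided that $M_*$ is large enough. Fix such an $M_*$. By
Lemma~\ref{lem:tree}, applied after rescaling, $F_i$ contains a diffuse
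Ahlfors $s_i$-regular set $A_i$. It remains to choose the integers
$M_h\ge M_*$ so that almost every projection of $F$ is nowhere dense.

\emph{Step 5: counting directions.}
Fix a stage $h$, with its point $q$. A point of
$X:=\prod_iX_i(h+1)$ is specified by a point of $\prod_iX_i(h)$ and by the
digits $d_{i,j}$ in \eqref{eq:generation}. Consider the positions $j$ with
\[
    \max_ij_i<j\le\min_ij_i+M_h,
\]
which occur in all $m$ factors. At each such position, subtract the smallest
of the first coordinates of $d_{1,j},\dots,d_{m,j}$ from all of these first
coordinates. The resulting tuple is reduced. By \eqref{eq:dilate}, this
operation dilates all $m$ factors by the same ratio about $q_1,\dots,q_m$, so
it does not change the ray from $q$ on which the point lies.

The number of remaining positions is bounded independently of $M_h$. By
\eqref{eq:reduced}, the set $X$ therefore lies on at most
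$C_hQ^{(l-\eta)M_h}$ rays from $q$, where $C_h$ does not depend on $M_h$.

Every $y\in F$ is within $\sqrt m\,r_{h+1}$ of $X$, and $|y-q|\ge2$. If
$\Pi_V(y)=\Pi_V(q)$, then the unit direction $\theta$ of one of these rays
satisfies $|\Pi_V\theta|\lesssim r_{h+1}\le Q^{-M_h}$. For each unit vector
$\theta$ we have $\gamma_{n,l}\{V:|\Pi_V\theta|\le r\}\lesssim r^l$
\cite[Lemma 3.11]{Mat95}. Hence
\[
    \gamma_{n,l}\{V:\Pi_V(q)\in\Pi_V(F)\}\lesssim C_hQ^{-\eta M_h}.
\]
This bound holds whatever the later choices are. Choose $M_h$ so large that
the left side is at most $2^{-h}$. Each $q\in\mathcal Q$ is used infinitely
often, and $\mathcal Q$ is countable. Thus, for almost every $V$,
\[
    \Pi_V(\mathcal Q)\cap\Pi_V(F)=\varnothing.
\]

Finally, for almost every $V$, the space $V^\perp$ contains a vector
$v=(v_1,\dots,v_m)$ with every $v_i\ne0$. Given $y\in\RR^n$, the point $y+tv$
lies in the closure of $\mathcal Q$ for large $t$, and it has the same
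projection as $y$. Hence $\Pi_V(\mathcal Q)$ is dense in $V$. The compact set
$\Pi_V(F)$ is therefore nowhere dense, and so is its subset
$\Pi_V(A_1\times\dots\times A_m)$.
\end{proof}

\bigskip
\noindent{\bf AI Disclosure:} This paper, including its proofs, was written by
an AI system.

\end{document}
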